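\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm, hyperref, enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{Claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Nil}{\mathcal{N}}

\begin{document}

\title[Degree Problem for maps between 3-manifolds]
{\bf Degree Problem for maps between 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Degree Problem asks for an algorithm which decides whether there
is a map of a given degree between two given closed oriented
3-manifolds. We show that there is no such algorithm, even for degree
one maps to the Heisenberg manifold, although there is one for each
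hyperbolic target. We also show that, if all dimensions are allowed,
the mapping degree sets are exactly the recursively enumerable sets
of integers containing zero.
\end{abstract}

\maketitle

\section{\large Introduction}

Let $M$ and $N$ be closed connected oriented manifolds of the same
dimension. Their {\em mapping degree set} is
\begin{equation*}
D(M,N)=\{\deg f\mid f:M\rightarrow N\}\subset\Z .
\end{equation*}
We say that $M$ {\em dominates} $N$ if $D(M,N)\neq\{0\}$. For a
3-manifold $N$, the {\em Degree Problem} for $N$ is to decide, from a
triangulation of a 3-manifold $M$ and an integer $d$, whether $d\in
D(M,N)$. The {\em Domination Problem} for $N$ is to decide whether
$M$ dominates $N$.

Whether one can decide the existence of a map of given degree between
3-manifolds, and in particular of a degree one map, is a basic
question of the subject (see Wang's survey \cite{Wang}). To our
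knowledge it has remained open. There are reasons to expect a
positive answer. Geometrization solves the homeomorphism problem
\cite{Kup} and many other decision problems for 3-manifolds
\cite{AFW}. The sets $D(N,N)$ have been determined \cite{SWWZ}, and
there is an effective criterion for the existence of a degree one map
to a lens space \cite{HWZ}. The set $D(M,N)$ is finite when $N$ is
hyperbolic \cite{Gromov} or has $\widetilde{SL}_2$ geometry
\cite{BG}, though finiteness alone gives no way to compute it.

Maps to an aspherical manifold correspond to homomorphisms to its
fundamental group, hence to solutions of an equation system. Liang
\cite{Liang} proved that equation systems can be solved in central
extensions of hyperbolic groups, and suggested that this should have
applications to maps between Seifert fibered spaces. His method is to
solve the system in the quotient group first, and then to study the
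obstruction to lifting the solution. In this paper we apply this
method to degrees.

Let $\Nil$ be the {\em Heisenberg manifold}, the circle bundle over
the torus with Euler number one. Our main result is the following.

\begin{theorem}\label{Main}
Let $d\neq 0$. There is no algorithm which decides whether a closed
oriented hyperbolic 3-manifold admits a map of degree $d$ to $\Nil$.
In particular, the existence of a degree one map between closed
oriented 3-manifolds is undecidable.
\end{theorem}

Over a hyperbolic base the same method gives the opposite answer.

\begin{theorem}\label{Positive}
Let $N$ be a closed oriented hyperbolic 3-manifold, or an oriented
circle bundle over a closed oriented surface of genus at least two.
Then the Degree Problem for $N$ is solvable.
\end{theorem}

When the degree is not specified we have the following.

\begin{theorem}\label{Domination}
\
\begin{enumerate}
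\item The Domination Problem for $\Nil$ and Hilbert's tenth problem
over $\Q$ are reducible to each other.
\item There is a closed oriented 3-manifold for which the Domination
Problem is unsolvable.
\end{enumerate}
\end{theorem}

Neofytidis, Wang and Wang \cite{NWW} asked which sets of integers
containing $0$ are mapping degree sets. Every finite one is, by
Costoya, Mu\~noz and Viruel \cite{CMV} (see also \cite{NSTWW}). On
the other hand, L\"oh and Uschold \cite{LU} observed that mapping
degree sets are recursively enumerable. The second part of the next
theorem says that there is no further restriction.

\begin{theorem}\label{Sets}
Let $A\subset\Z$ be recursively enumerable with $0\in A$.
\begin{enumerate}
\item There is a closed oriented hyperbolic 3-manifold $M$ such that
$D(M,\Nil)$ and $A$ contain the same squarefree integers. In
particular $D(M,\Nil)$ need not be recursive.
\item There are closed oriented 7-manifolds $M$ and $N$ with
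$D(M,N)=A$. The manifold $N$ does not depend on $A$.
\end{enumerate}
\end{theorem}

We do not know whether the second part holds in dimension three.

Our constructions draw on several earlier ideas. Encoding Diophantine
equations by commutators in nilpotent groups goes back to Roman'kov
\cite{Rom} and, for epimorphisms, to Remeslennikov \cite{Rem}. For
the Heisenberg group it was carried out by Duchin, Liang and Shapiro
\cite{DLS}. Hilbert's tenth problem was used in \cite{CKMVW} to show
that the extension problem for maps between finite complexes is
undecidable. In these works the relations of the source can be chosen
freely, which is not possible for a closed 3-manifold. Sullivan
\cite{Sul} showed that the cup product of a 3-manifold can be chosen
freely, and Turaev \cite{Tur} studied the realization of its higher
nilpotent invariants. We give an explicit construction of this kind
which controls the degrees of all maps to $\Nil$ at once.

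In Section \ref{P} we collect the results we quote, explain the idea
of the proof of Theorem \ref{Main} and describe the maps to $\Nil$.
Section \ref{construction} contains the construction of the
3-manifolds. Theorems \ref{Main} and \ref{Domination} are proved in
Section \ref{proof}, Theorem \ref{Positive} in Section
\ref{proof positive} and Theorem \ref{Sets} in Section
\ref{proof sets}.

\section{\large Preliminaries}\label{P}

\begin{convention}
Manifolds are smooth, closed, connected and oriented unless we say
otherwise. Algorithms receive and return them as triangulations.
Homology and cohomology have integer coefficients unless others are
shown.
\end{convention}

\subsection{Diophantine equations and degrees}

We use the negative solution of Hilbert's tenth problem in the
following form (see \cite{Mat}).

\begin{theorem}[Davis-Putnam-Robinson-Matiyasevich]\label{DPRM}
For every recursively enumerable $A\subset\Z$ there is an integer
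polynomial $P$ such that $d\in A$ if and only if
$P(d,z_1,\dots,z_k)=0$ has an integer solution. No algorithm decides
whether an integer polynomial has an integer zero.
\end{theorem}

A {\em quadratic system} in the variables $x_1,\dots,x_m$ is a finite
set of equations
\begin{equation}\label{quadratic}
\sum_{0\leq i,j\leq m}c_{ij}x_ix_j=0, \qquad c_{ij}\in\Z,
\end{equation}
where $x_0$ always stands for $1$. By introducing new variables for
monomials, one turns any polynomial equation into a quadratic system
whose solutions correspond bijectively to those of the equation, both
over $\Z$ and over $\Q$.

\begin{lemma}\label{Waring}
Let $A\subset\Z$ be recursively enumerable and let $\nu\geq 1$. There
are a quadratic system $\mathcal S$ and numbers
$\epsilon_1,\dots,\epsilon_m\in\{0,1,-1\}$ such that $A$ is the set
of values of $\sum_i\epsilon_ix_i^{\nu}$ on the integer solutions of
$\mathcal S$.
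\end{lemma}

\begin{proof}
By the Hilbert-Waring theorem there is $g$ such that every integer
has the form $x_1^\nu+\dots+x_g^\nu-x_{g+1}^\nu-\dots-x_{2g}^\nu$.
Substitute this expression for $d$ in Theorem \ref{DPRM} and pass to
a quadratic system.
\end{proof}

We recall some standard facts about degrees. The image of $\pi_1$
under a map of non-zero degree has finite index, and the index is one
if the degree is $\pm1$. If $N$ is aspherical, every homomorphism
$\phi:\pi_1(M)\rightarrow\pi_1(N)$ is induced by a map, unique up to
homotopy, whose degree we denote by $\deg\phi$. If moreover
$M=M_1\#M_2$ has dimension at least three, then $\deg\phi$ is the sum
of the degrees of the restrictions of $\phi$ to $\pi_1(M_1)$ and
$\pi_1(M_2)$. The next two lemmas are also known.

\begin{lemma}\label{gluing}
Let $f_i:M_i\rightarrow N_i$, $i=1,2$, be $\pi_1$-surjective maps of
the same degree $d\neq0$ between manifolds of dimension $n\geq3$.
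Then $d\in D(M_1\#M_2,N_1\#N_2)$.
\end{lemma}

\begin{proof}
By a theorem of Hopf (see \cite{BS}), a $\pi_1$-surjective map of
non-zero degree in dimension $n\geq3$ is homotopic to a map under
which some point has exactly one preimage. After a further homotopy
$f_i$ sends the complement of an open ball to the complement of an
open ball, and restricts to a map of degree $d$ between the boundary
spheres. Maps of spheres of equal degree are homotopic, so the two
maps can be joined across a collar.
\end{proof}

\begin{lemma}\label{hyperbolic}
From a 3-manifold $M$ one can compute a hyperbolic 3-manifold $M'$
and a degree one map $M'\rightarrow M$ which induces an isomorphism
on $H_1$.
\end{lemma}

\begin{proof}
By Myers \cite{Myers}, $M$ contains a null-homotopic knot with
hyperbolic complement. For large $k$ the result $M'$ of $1/k$ surgery
on it is hyperbolic by Thurston's Dehn surgery theorem, and
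$H_1(M')\cong H_1(M)$. A manifold obtained from $M$ by surgery on a
null-homotopic knot has a degree one map to $M$ \cite{BW}. This map
is onto on $H_1$, so it is an isomorphism on $H_1$.

To find such a pair, enumerate all triangulated 3-manifolds with
simplicial maps to $M$ and test the required properties.
Hyperbolicity is decidable by \cite{Man, Kup}.
\end{proof}

\subsection{Idea of the proof of Theorem \ref{Main}}

Let $N$ be a circle bundle over an aspherical surface $\Sigma$. We
have a central extension
\begin{equation*}
1\rightarrow\Z\rightarrow\pi_1(N)\rightarrow\pi_1(\Sigma)\rightarrow1 .
\end{equation*}
Following \cite{Liang}, we look for a homomorphism
$\pi_1(M)\rightarrow\pi_1(N)$ in two steps. First we choose a
homomorphism $\phi$ to $\pi_1(\Sigma)$. Then we solve a linear system
in $\Z$, with one equation for each triangle of $M$, whose right hand
side is the pullback by $\phi$ of the cocycle of the extension.

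When $\Sigma$ is hyperbolic the cocycle can be chosen bounded. Liang
uses rational constraints to sort the infinitely many $\phi$ into
finitely many classes, on each of which the right hand side is known.
In Section \ref{proof positive} we sort maps into finitely many
classes on each of which the degree is known.

When $\Sigma$ is the torus, $\phi$ is a pair of classes $a,b\in
H^1(M)$, and the linear system is solvable exactly when $a\cup b=0$.
This is a system of bilinear equations in $a$ and $b$. We choose $M$
so that it contains a homogeneous version of a given quadratic system
$\mathcal S$. Homogeneous equations only detect rational solutions.
So we also arrange that the degree of the lift is the square of the
homogenizing variable. Then degree one means that the solution is
integral.

There is one difficulty. By Poincar\'e duality each equation imposed
on $(a,b)$ comes with a new generator of $H_1(M)$. The values of $a$
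and $b$ on these generators are extra unknowns, and they could
contribute to the degree. To prevent this we first realize the cup
product on a manifold with an orientation reversing symmetry, which
forces all degrees to vanish. We then introduce the degree we want by
surgeries that preserve the cup product.

\begin{example}
For the three equations $x=1$, $2x=1$ and $x^2=2$ the construction
gives manifolds $M$ for which $D(M,\Nil)$ is $\{k^2\mid k\in\Z\}$,
$\{16k^2\mid k\in\Z\}$ and $\{0\}$, respectively. Only the first has
a degree one map to $\Nil$, and only the first two dominate $\Nil$.
\end{example}

\subsection{Maps to the Heisenberg manifold}

Let $M$ be a 3-manifold.

\begin{definition}\label{Hopf}
A pair $(a,b)$ of classes in $H^1(M)$ is {\em liftable} if $a\cup
b=0$. Choose closed 1-forms $\alpha,\beta$ representing $a,b$ and a
1-form $\gamma$ with $d\gamma=\alpha\wedge\beta$. The {\em Hopf
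invariant} of the liftable pair is
\begin{equation*}
h_M(a,b)=\int_M\gamma\wedge\alpha\wedge\beta .
\end{equation*}
\end{definition}

This is Whitehead's integral formula with the sphere replaced by the
torus. Its analogue for links is the Sato-Levine invariant
\cite{Sato}.

\begin{lemma}\label{natural}
The number $h_M(a,b)$ does not depend on the choices. We have
$h_M(-a,-b)=h_M(a,b)$, and $h_{M'}(f^*a,f^*b)=\deg f\cdot h_M(a,b)$
for any map $f:M'\rightarrow M$.
\end{lemma}

\begin{proof}
Two choices of $\gamma$ differ by a closed form, and the product of a
closed form with the exact form $\alpha\wedge\beta$ has integral
zero. If $\alpha$ is replaced by $\alpha+du$, we may replace $\gamma$
by $\gamma+u\beta$. By Stokes' theorem the integral changes by
\begin{equation*}
\int_M\gamma\wedge du\wedge\beta=\int_Mu\,d\gamma\wedge\beta
=\int_M u\,\alpha\wedge\beta\wedge\beta=0 .
\end{equation*}
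The same argument applies to $\beta$. For the last two statements use
the forms $(-\alpha,-\beta,\gamma)$ and
$(f^*\alpha,f^*\beta,f^*\gamma)$.
\end{proof}

Let $p:\Nil\rightarrow T^2=\R^2/\Z^2$ be the bundle projection and
let $\xi,\zeta$ be the coordinates on $\R^2$. There is a connection
form $\theta$ on $\Nil$ with integral $1$ over each fiber and
$d\theta=p^*(d\xi\wedge d\zeta)$. We orient $\Nil$ by $\theta\wedge
d\theta$. Then the pair $(p^*[d\xi],p^*[d\zeta])$ is liftable, since
the Euler class of a circle bundle pulls back to zero on its total
space, and its Hopf invariant is $1$.

\begin{lemma}\label{degree is Hopf}
$D(M,\Nil)=\{h_M(a,b)\mid (a,b)\text{ is liftable}\}$.
\end{lemma}

\begin{proof}
A map $f:M\rightarrow\Nil$ pulls the above pair back to a liftable
pair, whose Hopf invariant is $\deg f$ by Lemma \ref{natural}.
Conversely, a liftable pair $(a,b)$ is induced by a map $M\rightarrow
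T^2$. The pullback of the circle bundle $\Nil$ has Euler class $\pm
a\cup b=0$, so it has a section. Hence the map lifts to $\Nil$, and
the lift has degree $h_M(a,b)$.
\end{proof}

\section{\large Mirror braids and commutator surgeries}\label{construction}

In this section we construct 3-manifolds with prescribed cup product
and prescribed Hopf invariant.

\begin{convention}
A {\em marked} 3-manifold is a 3-manifold $M$ with an identification
$H_1(M)=\Z^n$. Thus $H^1(M)=\mathrm{Hom}(\Z^n,\Z)$. We regard
elements of $\Lambda^k\Z^n$ as alternating forms on $H^1(M)$ by
\begin{equation*}
(u_1\wedge\dots\wedge u_k)(a_1,\dots,a_k)=\det\big(a_i(u_j)\big).
\end{equation*}
The {\em cup form} $\mu_M\in\Lambda^3\Z^n$ is given by
$\mu_M(a,b,c)=\langle a\cup b\cup c,[M]\rangle$.
\end{convention}

For a marked manifold $H^2(M)\cong H_1(M)$ is torsion free. So by
Poincar\'e duality $(a,b)$ is liftable if and only if
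$\mu_M(a,b,c)=0$ for all $c$.

\subsection{Mirror braids}

Let $B$ be a pure braid on $n$ strands whose pairwise linking numbers
are zero. Let $M_B$ be the result of $0$-framed surgery on its
closure. The meridians form a basis of $H_1(M_B)$, so $M_B$ is
marked. We use two classical facts. The coefficients of $\mu_{M_B}$
are, up to a universal sign, Milnor's triple linking numbers
$\bar\mu(ijk)$ of the closure of $B$ (see \cite{CGO}). On pure braids
with zero linking numbers, $\bar\mu(ijk)$ is additive under
composition (see \cite{HL}).

Let $A_{ij}$ be the standard generators of the pure braid group. For
$i<j<k$ the Borromean braid $[A_{ij},A_{jk}]$ has
$\bar\mu(ijk)=\pm1$. Its triple linking numbers for other sets of
three strands vanish, because it becomes trivial when any one of the
strands $i,j,k$ is deleted. Hence every element of $\Lambda^3\Z^n$ is
$\mu_{M_B}$ for an explicit braid $B$, which recovers Sullivan's
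theorem \cite{Sul}.

\begin{lemma}\label{mirror}
From $\tau\in\Lambda^3\Z^n$ one can compute a marked 3-manifold $M$
with $\mu_M=2\tau$ such that $h_M(a,b)=0$ for every liftable pair.
\end{lemma}

\begin{proof}
Choose $B$ with $\mu_{M_B}=\tau$, and let $\bar B$ be obtained from
$B$ by changing every crossing. Reflection in the plane of the
diagram carries the closure of $B$ to the closure of $\bar B$. It
preserves the numbering and the orientations of the components and
the $0$-framings, and it reverses each meridian. So it induces a
diffeomorphism $M_B\rightarrow M_{\bar B}$ of degree $-1$ which acts
on $\Z^n$ as $-1$. Therefore
\begin{equation*}
\mu_{M_{\bar B}}=(-1)(-1)^3\mu_{M_B}=\tau .
\end{equation*}
Let $M=M_{B\bar B}$. By additivity $\mu_M=2\tau$.

The same reflection carries the closure of $B\bar B$ to the closure
of $\bar BB$. These two braids are conjugate in the pure braid group,
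so their closures are isotopic as numbered oriented links. We obtain
a diffeomorphism $\rho:M\rightarrow M$ of degree $-1$ which acts on
$H^1(M)$ as $-1$. For a liftable pair Lemma \ref{natural} gives
\begin{equation*}
h_M(a,b)=h_M(-a,-b)=h_M(\rho^*a,\rho^*b)=-h_M(a,b). \qedhere
\end{equation*}
\end{proof}

\subsection{Commutator surgeries}

The next lemma adds a square to the Hopf invariant, or subtracts one
from it.

\begin{lemma}\label{surgery}
Let $M$ be a marked 3-manifold, $\omega\in\Lambda^2\Z^n$ and
$\epsilon=\pm1$. One can compute a marked 3-manifold $M'$ with
$\mu_{M'}=\mu_M$ such that for every liftable pair
\begin{equation*}
h_{M'}(a,b)=h_M(a,b)+\epsilon\,\omega(a,b)^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Write $\omega=\sum_{i=1}^r u_i\wedge v_i$ and choose
$g_i,g_i'\in\pi_1(M)$ with homology classes $u_i,v_i$. Let $K$ be a
knot freely homotopic to $\prod_i[g_i,g_i']$, and let $X$ be its
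exterior. Since $K$ is null-homologous it has a Seifert surface. Let
$l\subset\partial X$ be the corresponding longitude, oriented like
$K$, and let $m$ be the meridian, oriented so that $m\cdot l=1$ on
$\partial X$. Let $M'$ be the Dehn filling of $X$ along $m+\epsilon
l$. Since $l=0$ in $H_1(X)$, we have
\begin{equation*}
H_1(M')=H_1(X)/\langle m\rangle=H_1(M),
\end{equation*}
and this marks $M'$.

Every class in $H^1(M)$ vanishes on $K$. So it is represented by a
closed form supported in the interior of $X$, and the extension of
this form by zero represents the corresponding class of $M'$. Triple
products of such forms are integrals over $X$. Hence
$\mu_{M'}=\mu_M$, and the two manifolds have the same liftable pairs.

Let $(a,b)$ be liftable. Choose $\alpha,\beta$ supported in the
interior of $X$, and $\gamma$ on $M$ with
$d\gamma=\alpha\wedge\beta$. Then $\gamma$ is closed on a
neighborhood of the solid torus around $K$, so $\int_m\gamma=0$. Put
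$w=\int_l\gamma=\int_K\gamma$. The knot $K$ bounds a map of a surface
$F$ of genus $r$ with one boundary component, which sends a
symplectic basis to the classes $u_i,v_i$. The pullbacks of $\alpha$
and $\beta$ vanish near $\partial F$, so they extend by zero to the
closed surface of genus $r$. Therefore
\begin{equation*}
w=\int_F\alpha\wedge\beta
=\sum_i\big(a(u_i)b(v_i)-a(v_i)b(u_i)\big)=\omega(a,b).
\end{equation*}

Let $\kappa$ be a closed 1-form on $X$ dual to the Seifert surface,
with $\int_m\kappa=1$ and $\int_l\kappa=0$. The form
$\gamma'=\gamma-\epsilon w\kappa$ is closed near $\partial X$, and
its integral over $m+\epsilon l$ is zero. So it extends to a closed
form on the new solid torus, and then $d\gamma'=\alpha\wedge\beta$ on
all of $M'$. By Stokes' theorem
\begin{equation*}
h_{M'}(a,b)-h_M(a,b)=-\epsilon w\int_X\kappa\wedge d\gamma
=\epsilon w\int_{\partial X}\kappa\wedge\gamma .
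\end{equation*}
The last integral equals
$\int_m\kappa\int_l\gamma-\int_l\kappa\int_m\gamma=w$.
\end{proof}

The following proposition summarizes the section.

\begin{proposition}\label{realization}
Let $\tau\in\Lambda^3\Z^n$, $\eta_0,\dots,\eta_m\in\Lambda^2\Z^n$ and
$\epsilon_0,\dots,\epsilon_m\in\Z$. One can compute a hyperbolic
3-manifold $M$ such that $D(M,\Nil)$ is the set of values of
$\sum_i\epsilon_i\,\eta_i(a,b)^2$ on the pairs
$a,b\in\mathrm{Hom}(\Z^n,\Z)$ with $\tau(a,b,\cdot)=0$.
\end{proposition}

\begin{proof}
Start with the manifold of Lemma \ref{mirror}. For each $i$ apply
Lemma \ref{surgery} $|\epsilon_i|$ times, with $\omega=\eta_i$ and
with the sign of $\epsilon_i$. By Lemma \ref{degree is Hopf} the
resulting manifold has the required degree set. Finally apply Lemma
\ref{hyperbolic}. The map given there is an isomorphism on $H^1$ and,
having degree one, is injective on $H^2$. So it induces a bijection
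of liftable pairs, which preserves Hopf invariants by Lemma
\ref{natural}.
\end{proof}

\section{\large Proof of Theorems \ref{Main} and \ref{Domination}}\label{proof}

Let $\mathcal S$ be a quadratic system in $x_1,\dots,x_m$. For
$x\in\Q^m$ let $\ell(x)$ be the least common denominator of its
coordinates. Recall that $x_0=1$.

\begin{theorem}\label{encoding}
From $\mathcal S$ and integers $\epsilon_0,\dots,\epsilon_m$ one can
compute a hyperbolic 3-manifold $M$ such that
\begin{equation*}
D(M,\Nil)=\{0\}\cup\Big\{k^2\ell(x)^4\sum_{i=0}^m\epsilon_ix_i^2
\ \Big|\ k\in\Z,\ x\in\Q^m\text{ solves }\mathcal S\Big\}.
\end{equation*}
\end{theorem}

\begin{proof}
Take symbols $U_0,\dots,U_m,V_0,\dots,V_m$. Let
$\omega_1,\dots,\omega_r$ be the list of the bivectors
\begin{equation*}
U_0\wedge U_i,\qquad V_0\wedge V_i,\qquad U_i\wedge V_0-U_0\wedge V_i
\qquad(1\leq i\leq m),
\end{equation*}
together with $\sum c_{ij}U_i\wedge V_j$ for each equation
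\eqref{quadratic} of $\mathcal S$. Take further symbols
$W_1,\dots,W_r$, and let $\Z^n$ be free abelian on all the $U_i$,
$V_i$ and $W_j$. Let $M$ be given by Proposition \ref{realization}
for
\begin{equation*}
\tau=\sum_{j=1}^r\omega_j\wedge W_j,\qquad \eta_i=U_i\wedge V_0 .
\end{equation*}
We have
\begin{equation}\label{expand}
\tau(a,b,c)=\sum_{j}\big(\omega_j(a,b)c(W_j)+\omega_j(b,c)a(W_j)
+\omega_j(c,a)b(W_j)\big).
\end{equation}

Let $x$ be a rational solution of $\mathcal S$, let $\ell=\ell(x)$
and let $k\in\Z$. Put $a(U_i)=k\ell x_i$ and $b(V_i)=\ell x_i$, and
let $a$ and $b$ vanish on all other basis elements. Then every
$\omega_j(a,b)$ is zero, so $\tau(a,b,\cdot)=0$ by \eqref{expand}.
Since $\eta_i(a,b)=k\ell^2x_i$, the number
$k^2\ell^4\sum\epsilon_ix_i^2$ lies in $D(M,\Nil)$.

Conversely, suppose $\tau(a,b,\cdot)=0$. Taking for $c$ the
coordinate dual to $W_j$ in \eqref{expand}, we get $\omega_j(a,b)=0$
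for all $j$. Consider the vectors $u_i=(a(U_i),b(U_i))$ and
$v_i=(a(V_i),b(V_i))$ in $\Z^2$. They satisfy
\begin{equation}\label{determinants}
\det(u_0,u_i)=\det(v_0,v_i)=0,\qquad\det(u_i,v_0)=\det(u_0,v_i),
\end{equation}
and $\sum c_{ij}\det(u_i,v_j)=0$ for each equation of $\mathcal S$.
The corresponding degree is $\sum\epsilon_i\det(u_i,v_0)^2$. Put
$\Delta=\det(u_0,v_0)$.

Suppose $\Delta=0$. If some $\det(u_i,v_0)$ were non-zero, then
$u_0\neq0$ by \eqref{determinants}. Both $u_i$ and $v_0$ would then
be rational multiples of $u_0$, a contradiction. So the degree is
zero.

Suppose $\Delta\neq0$. By \eqref{determinants} there are $x_i\in\Q$
with $u_i=x_iu_0$ and $v_i=x_iv_0$. Then
$\det(u_i,v_j)=x_ix_j\Delta$, so $x$ solves $\mathcal S$. All the
vectors $x_iu_0$ and $x_iv_0$ are integral, so $u_0$ and $v_0$ lie in
$\ell(x)\Z^2$. Hence $\Delta=k\ell(x)^2$ for an integer $k$, and the
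degree is $k^2\ell(x)^4\sum\epsilon_ix_i^2$.
\end{proof}

Let $M(\mathcal S,d)$ be the manifold obtained for $\epsilon_0=d$ and
$\epsilon_1=\dots=\epsilon_m=0$. The non-zero elements of its degree
set are the numbers $dk^2\ell(x)^4$ with $k\neq0$. So it has a map of
degree $d$ to $\Nil$ if and only if $\mathcal S$ has an integer
solution. Theorem \ref{Main} now follows from Theorem \ref{DPRM}.

\begin{proof}[Proof of Theorem \ref{Domination}]
(1) The manifold $M(\mathcal S,1)$ dominates $\Nil$ if and only if
$\mathcal S$ has a rational solution. This gives one reduction.

For the other, let $M$ be any triangulated 3-manifold. For a
simplicial cochain $u$ let $\hat u$ be its Whitney form. It is
piecewise polynomial and linear in $u$, and $d\hat u=\widehat{\delta
u}$. If $a,b$ are 1-cocycles, then $\hat a\wedge\hat b$ has constant
coefficients on each simplex. So it is the Whitney form of a
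2-cochain $a*b$, which is bilinear in $a,b$ with rational
coefficients. The proof of Lemma \ref{natural} uses only Stokes'
theorem, so $h_M$ can be computed with piecewise smooth forms.
Consider the following system, whose unknowns are 1-cochains $a,b,c$
and a number $z$:
\begin{equation*}
\delta a=\delta b=0,\qquad\delta c=a*b,\qquad
z\int_M\hat c\wedge\hat a\wedge\hat b=1 .
\end{equation*}
It is a computable system of polynomial equations over $\Q$. A
liftable pair with non-zero Hopf invariant gives a rational solution.
Conversely, given a rational solution, we can multiply $a$ and $b$ by
a positive integer so that they become integral and their cup
product, which is a torsion class, becomes zero. The Hopf invariant
remains non-zero. By Lemma \ref{degree is Hopf} the system has a
rational solution if and only if $M$ dominates $\Nil$.

(2) By Lemma \ref{hyperbolic} there is a hyperbolic 3-manifold $P$
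with a degree one map to $\Nil\#(-\Nil)$. Thus both $1$ and $-1$ lie
in $D(P,\Nil)$. Let $M=M(\mathcal S,1)$. We show that $M\#P$
dominates $\Nil\#P$ if and only if $1\in D(M,\Nil)$. The Domination
Problem for $\Nil\#P$ is then unsolvable.

The ``if'' part follows from Lemma \ref{gluing}. For the converse,
note that $D(M,\Nil)$ contains no negative number. If $d\in D(M,P)$,
then both $d$ and $-d$ lie in $D(M,\Nil)$. So $D(M,P)=\{0\}$.

Let $f:M\#P\rightarrow\Nil\#P$ have degree $d\neq0$, and compose it
with the map pinching $\Nil\#P$ to $P$. Since $D(M,P)=\{0\}$, the
induced endomorphism of $\pi_1(P)$ has degree $d$. As $P$ has
positive simplicial volume, $d=\pm1$. So this endomorphism is onto,
and it is an automorphism because $\pi_1(P)$ is Hopfian. Hence $f_*$
embeds $\pi_1(P)$ in $\pi_1(\Nil)*\pi_1(P)$. The group $\pi_1(P)$ is
freely indecomposable and not cyclic. By Kurosh's theorem its image
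is conjugate into a factor, which must be $\pi_1(P)$. Now compose $f$
with the map pinching $\Nil\#P$ to $\Nil$. This map has degree $d$
and is trivial on $\pi_1(P)$. So $d\in D(M,\Nil)$, and therefore
$d=1$.
\end{proof}

\section{\large Proof of Theorem \ref{Positive}}\label{proof positive}

We use the main result of \cite{Liang}, which extends the case of
hyperbolic groups due to Rips and Sela \cite{RS} and to Dahmani and
Guirardel \cite{DGu}.

\begin{theorem}[Liang]\label{Liang}
There is an algorithm which, given a finite presentation of a central
extension of a hyperbolic group by a finitely generated abelian
group, and a finite system of equations with constants in this
extension, decides whether the system has a solution.
\end{theorem}

In the next two lemmas $N$ is either a 3-manifold as in Theorem
\ref{Positive} or a surface of genus at least two. Put $k=\dim N$ and
$E=\pi_1(N)$. The manifold $N$ is aspherical, and $E$ has a central
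subgroup $Z$, trivial or infinite cyclic, with $E/Z$ hyperbolic.

\begin{lemma}\label{constraints}
Given a finitely presented group $K$, a finite quotient
$\pi:E\rightarrow Q$ and a homomorphism $\psi:K\rightarrow Q$, one
can decide whether $\psi=\pi\phi$ for some $\phi:K\rightarrow E$.
\end{lemma}

\begin{proof}
Let $E$ act on the additive group of $\mathbb F_2[Q]$ by left
multiplication, and put $E^+=\mathbb F_2[Q]\rtimes E$. The subgroup
$Z\cap\ker\pi$ is central in $E^+$. The quotient by it maps onto
$E/Z$ with finite kernel, so it is hyperbolic. A presentation of
$E^+$ is computable, and Theorem \ref{Liang} applies to it.

Let $v\in\mathbb F_2[Q]$ be the basis element given by the identity
of $Q$. An element of $E^+$ commutes with $v$ if and only if its
projection to $E$ lies in $\ker\pi$. Let $K=\langle g_i\mid
r_j\rangle$, and choose $c_i\in E$ with $\pi(c_i)=\psi(g_i)$.
Consider the system
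\begin{equation*}
r_j(c_1X_1,c_2X_2,\dots)=1,\qquad [X_i,v]=1
\end{equation*}
in $E^+$. A lift $\phi$ gives the solution $X_i=c_i^{-1}\phi(g_i)$.
Conversely, the projection of a solution to $E$ defines a lift.
\end{proof}

For a map $f:M\rightarrow N$ and a $k$-cycle $z$ in $M$, define
$\deg_zf$ by $f_*[z]=\deg_zf\cdot[N]$.

\begin{lemma}\label{predicting}
Given a 3-manifold $M$, simplicial $k$-cycles $z_1,\dots,z_r$ in $M$,
and an integer $B$ with $|\deg_{z_i}f|\leq B$ for all $i$ and all
$f:M\rightarrow N$, one can compute the set of all vectors
$(\deg_{z_1}f,\dots,\deg_{z_r}f)$.
\end{lemma}

\begin{proof}
The group $E$ is good in the sense of Serre. Indeed $\Z$ and surface
groups are good, so are extensions of either one by the other, and
goodness is a commensurability invariant (see \cite{GJZ}). This
covers the hyperbolic case because hyperbolic 3-manifolds virtually
fiber over the circle \cite{Agol}. Goodness implies that every class
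in $H^k(E;\Z/q)$ is pulled back from a finite quotient of $E$.

Let $q=2B+1$. By enumeration we can find a finite quotient
$\pi:E\rightarrow Q$ and a $k$-cocycle $\vartheta$ on $Q$ with values
in $\Z/q$ such that $\langle\pi^*\vartheta,[N]\rangle=1$. If $f$
induces $\phi:\pi_1(M)\rightarrow E$, then
\begin{equation*}
\deg_{z_i}f\equiv\langle(\pi\phi)^*\vartheta,z_i\rangle \pmod q .
\end{equation*}
By the choice of $q$, the vector of $f$ can be computed from
$\pi\phi$. There are finitely many homomorphisms $\pi_1(M)\rightarrow
Q$, and Lemma \ref{constraints} tells us which of them have the form
$\pi\phi$.
\end{proof}

Now let $N$ be as in Theorem \ref{Positive}, and let $M$ be
triangulated with $T$ tetrahedra. It remains to find the bound $B$.
Constants which depend only on $N$ may be built into the algorithm.

\vspace{2mm}
{\bf Case 1}: $N$ is hyperbolic. Its simplicial volume $\|N\|$ is
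positive and $|\deg f|\cdot\|N\|\leq\|M\|\leq T$ \cite{Gromov}. Lemma
\ref{predicting}, applied to the fundamental cycle, computes
$D(M,N)$.

\vspace{2mm}
In the other cases $N$ is a circle bundle over a surface $\Sigma$,
and we regard $\Gamma=\pi_1(\Sigma)$ as a lattice in $PSL_2(\R)$. Fix
$o\in\mathbb H^2$, and let $\sigma(g,g')$ be the signed area of the
geodesic triangle $(o,go,gg'o)$. This is a bounded continuous cocycle
on $PSL_2(\R)$, and its restriction to $\Gamma$ generates
$H^2(\Gamma;\R)$. We order the vertices of $M$ and choose a maximal
tree, so that group cochains pull back to simplicial cochains on $M$.

\vspace{2mm}
{\bf Case 2}: $N=\Sigma\times S^1$. A map to $N$ is given by a map
$f:M\rightarrow\Sigma$ and a class in $H^1(M)$. Its degree is
$\deg_zf$, where $z$ is Poincar\'e dual to that class. Let
$z_1,\dots,z_r$ generate $H_2(M)$. Then $D(M,N)$ is the union over
$f$ of the subgroups of $\Z$ generated by
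$\deg_{z_1}f,\dots,\deg_{z_r}f$. Since $\sigma$ is bounded,
$|\deg_{z_i}f|$ is at most a constant times the $\ell^1$-norm of
$z_i$. So Lemma \ref{predicting}, applied to $\Sigma$, computes
$D(M,N)$ as a finite union of subgroups.

\vspace{2mm}
{\bf Case 3}: the Euler number is not zero. Hartnick and Ott
\cite{HO} proved that the continuous bounded cohomology
$H^4_{cb}(PSL_2(\R);\R)$ vanishes. So $\sigma\cup\sigma=\delta\eta$
for a bounded 3-cochain $\eta$. We use the same letters for the
pullbacks of $\sigma$ and $\eta$ to $E$. As the Euler number is not
zero, $\sigma=\delta t$ for a function $t:E\rightarrow\R$. Then
\begin{equation*}
\Theta=t\cup\sigma-\eta
\end{equation*}
is a 3-cocycle on $E$.

The restriction $t|_Z$ is a homomorphism. It is not zero, for
otherwise $t$ would descend to a primitive of $\sigma$ on $\Gamma$.
In the Hochschild-Serre spectral sequence we have $H^3(E;\R)\cong
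H^2(\Gamma;H^1(Z;\R))$, and $\Theta$ corresponds to $\pm
t|_Z\otimes[\sigma]\neq0$. Hence
$\lambda=\langle\Theta,[N]\rangle\neq0$.

Let $\phi:\pi_1(M)\rightarrow E$, and denote the pulled back
simplicial cochains by $t_\phi,\sigma_\phi,\eta_\phi$. Then
\begin{equation*}
\lambda\deg\phi=\langle t_\phi\cup\sigma_\phi-\eta_\phi,[M]\rangle .
\end{equation*}
By linear algebra we can compute $C$ such that every real
2-coboundary $u$ on $M$ has a primitive of sup norm at most
$C\|u\|_\infty$. Replacing $t_\phi$ by such a primitive of
$\sigma_\phi$ changes $t_\phi\cup\sigma_\phi$ by the product of a
cocycle and a coboundary, so it does not change the right hand side.
Therefore
\begin{equation*}
|\lambda|\,|\deg\phi|\leq T\big(C\|\sigma\|_\infty^2+\|\eta\|_\infty\big).
\end{equation*}
Again Lemma \ref{predicting} computes $D(M,N)$. This proves Theorem
\ref{Positive}.

\section{\large Proof of Theorem \ref{Sets}}\label{proof sets}

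\subsection{Dimension three}
Take $\mathcal S$ and $\epsilon_1,\dots,\epsilon_m$ from Lemma
\ref{Waring} with $\nu=2$. Put $\epsilon_0=0$, and let $M$ be given
by Theorem \ref{encoding}. Integer solutions and $k=1$ show that
$A\subset D(M,\Nil)$. For any rational solution $x$ the number
$\ell(x)^2\sum\epsilon_ix_i^2$ is an integer, so the corresponding
degree is divisible by $(k\ell(x))^2$. If the degree is squarefree,
then $k=\pm1$ and $x$ is integral, so the degree lies in $A$. This
proves (1). To get a non-recursive degree set, let $A$ consist of $0$
and a recursively enumerable, non-recursive set of primes.

\subsection{Dimension seven}
Here we replace the Heisenberg group by a longer tower of central
extensions, in which denominators can be excluded.

Let $R=\Z[s]/(s^6)$, and let $L=R\rtimes\langle t\rangle$, where $t$
has infinite order and acts on the additive group of $R$ as
multiplication by $1+s$. We write $y$ for the element $1\in R$. The
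group $L$ is torsion free, nilpotent of class $6$ and generated by
$t$ and $y$. It is the fundamental group of an oriented aspherical
7-manifold $Y$, a $T^6$-bundle over the circle. We have
$H_1(L)=\Z^2$, and $L/s^2R$ is the Heisenberg group.

The {\em exponent} of $g\in L$ is its image in $L/R=\Z$. If $g$ has
exponent $k$ and $q\in R$, then
\begin{equation}\label{commutator}
[g,q]=\big((1+s)^k-1\big)q=(ks+\cdots)q .
\end{equation}

\begin{lemma}\label{endomorphisms}
Let $\psi$ be an endomorphism of $L$, and let $k$ be the exponent of
$\psi(t)$. If $\deg\psi\neq0$, then $\psi(y)\in R$. If $\psi(y)$ lies
in $R$ and has constant term $c$, then $\deg\psi=k^{16}c^6$.
\end{lemma}

\begin{proof}
If $\deg\psi\neq0$, the image has finite index, so $\psi$ has
non-zero determinant on $H_1(L)$. Up to sign this determinant is the
coefficient of $s$ in $\psi([t,y])\in sR$. Since $\psi(y)$ commutes
with $\psi([t,y])$, it has exponent zero by \eqref{commutator}.

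If $\psi(y)\in R$, then $\psi(s^j)=((1+s)^k-1)^j\psi(y)$ by
\eqref{commutator}. So $\psi$ acts on $R$ by a triangular matrix with
diagonal entries $k^jc$, $0\leq j\leq5$. The degree is $k$ times its
determinant.
\end{proof}

Take $\mathcal S$ and $\epsilon_1,\dots,\epsilon_m$ from Lemma
\ref{Waring} with $\nu=16$. Let $G$ be the largest nilpotent quotient
of class at most $6$ of the group with generators
$u,t_0,\dots,t_m,e_1,\dots,e_m$ and the following relations.
\begin{enumerate}[(a)]
\item For each $i$, the pair $(t_i,u)$ satisfies the defining
relations of $L$ in the generators $(t,y)$. Thus $t\mapsto t_i$,
$y\mapsto u$ defines a homomorphism $\iota_i:L\rightarrow G$.
\item For $i\geq1$, we have $[t_0,t_i]=[e_i,u]=1$ and
\begin{equation*}
[t_0,e_i]=[t_i,[t_i,[t_i,[t_i,[t_i,u]]]]].
\end{equation*}
\item For each equation \eqref{quadratic} of $\mathcal S$,
\begin{equation*}
\prod_{i,j}[t_i,[t_j,[t_0,[t_0,[t_0,u]]]]]^{c_{ij}}=1 .
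\end{equation*}
\end{enumerate}

The group $G$ is finitely presented. Form the connected sum of the
manifolds $\epsilon_iY$ with $\epsilon_i\neq0$ and of enough copies
of $S^1\times S^6$ that the $\iota_i$ extend to an epimorphism from
its fundamental group onto $G$. Surgery on finitely many circles
which normally generate the kernel gives a manifold $M_1$ with
$\pi_1(M_1)=G$. The trace of the surgery is a bordism over $K(G,1)$.
So for every $\phi:G\rightarrow L$ we have
\begin{equation}\label{sum}
\deg\phi=\sum_{i=1}^m\epsilon_i\deg(\phi\iota_i).
\end{equation}

\begin{Claim}\label{surjective degrees}
The non-zero degrees of epimorphisms $G\rightarrow L$ are exactly the
non-zero elements of $A$.
\end{Claim}

\begin{proof}
Let $x$ be an integer solution of $\mathcal S$. Put $\phi(u)=y$,
$\phi(t_i)=t^{x_i}$ and $\phi(e_i)=x_i^5s^4$. The relations (a) hold
because $s\mapsto(1+s)^{x_i}-1$ defines a ring endomorphism of $R$.
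The relations (b) and (c) hold by \eqref{commutator}. Since $x_0=1$,
the homomorphism $\phi$ is onto. By \eqref{sum} and Lemma
\ref{endomorphisms} its degree is $\sum\epsilon_ix_i^{16}$.

Conversely, let $\phi$ be an epimorphism of non-zero degree, and let
$k_i$ be the exponent of $\phi(t_i)$. Some $\phi\iota_j$ with
$j\geq1$ has non-zero degree. So $k_j\neq0$, and $\phi(u)$ lies in
$R$ and has constant term $c\neq0$. Each $\phi(e_i)$ commutes with
$\phi(u)$, so it lies in $R$. The last relation in (b) gives
\begin{equation*}
\big((1+s)^{k_0}-1\big)\phi(e_i)=k_i^5c\,s^5 .
\end{equation*}
Taking $i=j$ we see that $k_0\neq0$. Comparing lowest order terms, we
then find that $\phi(e_i)\in s^4R$ and that $k_0$ divides $k_i^5c$
for all $i$.

Now consider the images of the generators in $H_1(L)=\Z^2$. The $e_i$
map to zero and $u$ maps to $(0,c)$. The $t_i$ commute with $t_0$, so
their images are rational multiples of the image of $t_0$. They
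therefore generate a cyclic group, with a generator $(k,p)$ where
$k=\gcd(k_0,\dots,k_m)$. Since $\phi$ is onto, $k=1$ and $c=\pm1$. A
prime dividing $k_0$ would divide every $k_i$, so $k_0=\pm1$. By (c)
the integers $x_i=k_i/k_0$ solve $\mathcal S$, and
$\deg\phi=\sum\epsilon_ix_i^{16}\in A$.
\end{proof}

To exclude maps which are not $\pi_1$-surjective we take connected
sums.

\begin{Claim}
$D(M_1\#M_1,Y\#Y)=A$.
\end{Claim}

\begin{proof}
Both sets contain $0$. By Claim \ref{surjective degrees} and Lemma
\ref{gluing} the left hand side contains $A$.

Let $\phi:G_1*G_2\rightarrow L_1*L_2$ be induced by a map of degree
$d\neq0$, where the $G_i$ are copies of $G$ and the $L_j$ are copies
of $L$. Let $p_j$ be the projection to $L_j$. For $j=1,2$ we have
\begin{equation*}
d=\deg(p_j\phi|_{G_1})+\deg(p_j\phi|_{G_2}).
\end{equation*}
By Kurosh's theorem the nilpotent group $\phi(G_i)$ is cyclic or is
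conjugate into a factor. If it is cyclic, $G_i$ contributes zero to
both sums. Otherwise $G_i$ contributes to at most one of them. So
after renumbering, $\phi(G_i)$ is conjugate into $L_i$ and
$p_i\phi|_{G_i}$ has degree $d$, for $i=1,2$. In particular
$\phi(G_i)$ is isomorphic to a subgroup of finite index in $L$. Such
a subgroup has first Betti number $2$, because $L$ is nilpotent.
Hence the image of $\phi$ has first Betti number at most $4$.

The image of $\phi$ has some finite index $n$. In the corresponding
cover of $Y\#Y$, the connected sum sphere lifts to $n$ spheres. They
cut the cover into $v\geq2$ pieces, each a punctured finite cover of
$Y$. So the first Betti number of the image is
\begin{equation*}
2v+(n-v+1)\geq n+3 .
\end{equation*}
It follows that $n=1$. Thus $p_1\phi$ is onto, and it is trivial on
$G_2$. So $p_1\phi|_{G_1}$ is an epimorphism of degree $d$, and $d\in
A$ by Claim \ref{surjective degrees}.
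\end{proof}

Since $N=Y\#Y$ does not depend on $A$, this completes the proof of
Theorem \ref{Sets}.

\end{document}
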